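# Estimating the Value of an Optimal Allocation Is as Hard as Learning the Allocation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether the value of an optimal allocation can be estimated more accurately than the allocation can be learned. For every class of allocation rules and every covariate distribution, we show that the minimax error for the optimal value equals the minimax regret plus $n^{-1/2}$, up to a factor $n^{o(1)}$. This holds for any number of treatments, whether or not the class is known to contain the first-best rule. It also holds under a margin assumption when the covariate density is only bounded above. Thus the small regret that existing methods require for root-$n$ inference is necessary up to the same factor, and no debiasing method improves on the rate exponent of sample splitting. The proof rests on a moment matching theorem that needs no product structure. Every large finite set carries a prior for which weighted sums of independent draws are statistically determined by a few power sums of the weights.

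## 1 Introduction

An agency considering a targeted program often wants to know what targeting could achieve before it commits to a rule. So does a hospital that benchmarks its doctors against the best diagnostic rule, or a lender deciding whether to collect new applicant features. In each case the object of interest is a single number, the optimal value.

Let $X$ be a covariate, let $Y_0,\ldots,Y_J$ be the potential outcomes, and put $g_j(x)=\mathbb E(Y_j\mid X=x)$. For a class $\Pi$ of rules $\phi:\mathcal X\to\{0,\ldots,J\}$, define

$$
W(\phi)=\mathbb E\,g_{\phi(X)}(X),\qquad \gamma=\sup_{\phi\in\Pi}W(\phi). \tag{1}
$$

If $\Pi$ contains the first-best rule, then $\gamma=\mathbb E\max_j g_j(X)$. This is the social welfare potential of Feng, Hong and Nekipelov (2024), with their weights absorbed into the outcomes.

The usual way to estimate $\gamma$ is to learn a rule $\hat\phi$ on one part of the sample and evaluate it on the other. The error is the regret $\gamma-W(\hat\phi)$ plus a sampling error of order $n^{-1/2}$. Margin assumptions and first step rate conditions serve to make the regret negligible.

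Is the regret term necessary? A scalar is often much easier to estimate than the function that defines it. In linear models with Gaussian covariates, the optimal value can indeed be estimated long before a good rule can be found (Kong, Valiant and Brunskill, 2020). One might hope that higher order debiasing gives a similar gain for general classes of rules.

We show that it does not, in models that restrict the rule and leave the regression functions otherwise free. Write $\mathrm{Est}_n$ for the minimax error in estimating $\gamma$ and $\mathrm{Reg}_n$ for the minimax regret. For every $\Pi$ and every covariate distribution,

$$
c\,e^{-2\sqrt{\log n\,\log\log n}}\left(\mathrm{Reg}_n+n^{-1/2}\right)\;\le\;\mathrm{Est}_n\;\le\;\mathrm{Reg}_{\lfloor n/2\rfloor}+Cn^{-1/2}. \tag{2}
$$

The constants depend on neither the class nor the distribution, so both may change with $n$. The right inequality is sample splitting. The left inequality is our contribution.

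The idea is easiest to see when $J=1$. Draw rules $\phi_0,\ldots,\phi_R$ independently from a prior on $\Pi$, and let the treatment effect be their weighted vote,

$$
g_1-g_0=h\sum_{l=0}^R a_l\,(2\phi_l-1).
$$

If $a_0$ exceeds the sum of the other weights, then $\phi_0$ is the first-best rule. With $\sum_l a_l$ fixed, the prior mean of $\gamma$ is affine in $a_0$, and its slope is $h$ times the mean disagreement of two draws. In contrast, the $r$th cumulant of the vote depends on the weights only through $\sum_l a_l^r$. We therefore move $a_0$ while holding the first $R$ power sums fixed.

The difficulty is to prove that the data cannot detect this move. The coordinates of a random rule can be dependent in arbitrary ways, and its higher cumulants can be large. Section 3 shows that every large packing carries a prior for which this problem disappears. Section 4 proves (2) and expresses both rates through packing numbers. Section 5 draws the consequences for root-$n$ inference, for particular classes, and for classification and the ROC curve. Proofs are in the appendix.

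## 2 Literature

Inference on the optimal value is studied by Luedtke and van der Laan (2016), Feng, Hong and Nekipelov (2024), Chen, Chen and Gao (2025) and Whitehouse, Chen, Austern and Syrgkanis (2025) for the first-best rule. Whitehouse, Brunskill and Syrgkanis (2026) treat restricted classes. These papers give sufficient conditions, which either require or imply small regret. Hirano and Porter (2012) show that nondifferentiability rules out regular estimation, which is a different obstruction from a slow rate.

Following Manski (2004), regret has been analyzed by Kitagawa and Tetenov (2018), Athey and Wager (2021) and Mbakop and Tabord-Meehan (2021). The corresponding classification theory includes Benedek and Itai (1991), Mammen and Tsybakov (1999), Massart and Nédélec (2006) and Audibert and Tsybakov (2007). Our regret upper bound is a chaining argument in this tradition, and we claim no novelty for its method.

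The closest work compares estimation with learning. Kong and Valiant (2018) and Kong, Valiant and Brunskill (2020) obtain sublinear sample sizes for estimating optimal values in high dimensional linear models. Lee et al. (2023) extend this to other designs with known moments, and exhibit particular designs for which no gain is possible. In property testing the comparison goes back to Goldreich, Goldwasser and Ron (1998). Blais, Ferreira Pinto and Harms (2021) prove that testing is nearly as hard as learning for classes with a shattering property, when the covariate distribution is chosen adversarially. Blum and Hu (2018) show that actively chosen labels can make distance estimation much cheaper. Niles-Weed and Rigollet (2022) prove that estimating the Wasserstein distance is nearly as hard as estimating a measure in that distance. We know of no earlier result that covers every class under every fixed covariate distribution.

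Moment matching for nonsmooth functionals is due to Lepski, Nemirovski and Spokoiny (1999). It was developed by Cai and Low (2011), Wu and Yang (2016) and Jiao, Han and Weissman (2018). These arguments use priors with independent coordinates. When $\Pi$ contains a suitable hypercube of rules, they lose only logarithmic factors and are sharper than (2). A general class need not come with such a hypercube.

Our replacement for independence combines several known ideas. The link between entropy envelopes and maximal correlation comes from Ahlswede and Gács (1976) and Anantharam et al. (2013). Giving up some entropy to control correlations is the theme of Eldan (2020). Our expansion is a form of the cumulant expansion of Barbour (1986), and Fathi (2021) controls related remainders with a Poincaré inequality. Matching power sums is used for scalar sums of indicators by Daskalakis and Papadimitriou (2015), and Chebyshev constructions of matching moments appear in Kong and Valiant (2017).

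## 3 Moment matching without product structure

Let $\mathbb V$ be a finite dimensional inner product space. For a polynomial map $G$ on $\mathbb V$, let $\nabla^rG$ be the tensor of its $r$th derivatives in an orthonormal basis. The norm $\|\nabla^rG\|$ is the square root of the sum of squares of all its entries. We write $\mathrm{Ent}(w)$ for the Shannon entropy of a prior $w$. No constant in this section depends on the dimension.

### 3.1 Regular priors on finite sets

A nondegenerate measure on a finite set cannot satisfy the usual Poincaré inequality. It can satisfy a version with derivatives of all orders, at a small cost in entropy.

**Lemma 3.1.1.** *Let $S\subset\mathbb V$ be finite with diameter at most $b$, and let $\sigma>0$. There is a probability $w$ on $S$ with $\mathrm{Ent}(w)\ge\log|S|-b^2/\sigma^2$ such that, for every real polynomial $G$,*

$$
\mathrm{Var}_w(G)\le\sum_{r\ge1}\frac{\sigma^{2r}}{r!}\,\mathbb E_w\|\nabla^rG\|^2. \tag{3}
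$$

The prior maximizes its entropy minus twice the information carried by a Gaussian observation of the draw. Inequality (3) follows from the second order condition at the maximum. Iterating it gives an expansion with a small remainder.

**Lemma 3.1.2.** *Let $w$ be a probability satisfying (3) on a finite set of diameter at most $b$, and let $R\ge1$. There are linear functionals $\chi_0,\ldots,\chi_{R-1}$, depending only on $w$ and $R$, with the following property. If $G:\mathbb V\to\mathbb V$ is a polynomial map with*

$$
\mathbb E_w\|\nabla^rG\|^2\le K\,(r+1)!\,M^r\quad\text{for all }r\ge R,
$$

*and $\sigma^2M\le1/2$, then*

$$
\left|\mathbb E_w\langle\theta,G(\theta)\rangle-\sum_{r=0}^{R-1}\chi_r\left(\mathbb E_w\nabla^rG\right)\right|\le2b\sqrt K\,(4R\sigma^2M)^{R/2}.
$$

### 3.2 Matching power sums

Now let $Q$ be a probability measure, and let $\mathbb V\subset L^2(Q)$ consist of bounded functions with mean zero. Fix a bounded probability density $q_0$ and a bounded statistic $T$ of $n$ observations. Put

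$$
F(v)=\int T(z_1,\ldots,z_n)\prod_{i=1}^n(q_0+v)(z_i)\,dQ^n,\qquad v\in\mathbb V.
$$

This polynomial is the mean of $T$ whenever $q_0+v$ is a density.

**Lemma 3.2.1.** *If $q=q_0+v\ge1/2$, then $\|\nabla^rF(v)\|^2\le r!\,(2n)^r\,\mathrm{Var}_q(T)$ for all $r\ge1$.*

**Definition 3.2.1** (Matching path). A matching path of order $R$ is a $C^1$ map $a=(a_0,\ldots,a_R):[0,1]\to[0,3]^{R+1}$ such that $\sum_l\int_0^1|\dot a_l(t)|\,dt\le2$ and $\sum_la_l(t)^r$ is constant in $t$ for $r=1,\ldots,R$.

**Theorem 3.2.2.** *Let $S\subset\mathbb V$ be finite, with $|S|\ge16$ and diameter at most $b$. Let $R\ge2$ be an integer with*

$$
144\,R\,n\,b^2\le(\log|S|)^{1-1/R}. \tag{4}
$$

*There is a probability $w$ on $S$ such that independent draws $\theta_0,\ldots,\theta_R$ from $w$ satisfy the following.*

1. *$\mathbb P(\theta_0\ne\theta_1)\ge1/4$.*
2. *Let $a$ be a matching path of order $R$ and put $\Theta_t=\sum_la_l(t)\theta_l$. Suppose that, for all $t$ and all values of the draws, $q_0+\Theta_t\ge1/2$ and the variance of $T$ under this density is at most $V$. Then*

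$$
|\mathbb EF(\Theta_1)-\mathbb EF(\Theta_0)|\le\sqrt V.
$$

Fano's inequality says that a point of $S$ cannot be identified when $nb^2$ is small relative to $\log|S|$. Under the slightly stronger condition (4), the mean of a statistic cannot move along a matching path by more than its largest standard deviation. We will use the following path.

**Lemma 3.2.3.** *For each $R\ge2$ there is a matching path of order $R$ with*

$$
\sum_{l=0}^Ra_l(t)=\frac52,\qquad a_0(t)\ge2,\qquad a_0(1)-a_0(0)\ge(12R)^{-R}.
$$

## 4 Optimal value and regret

### 4.1 Models

Let $\Pi$ be any nonempty class of measurable rules. Fix a probability measure $\mu$ on $\mathcal X$ and a constant $\bar f\ge1$, and put $h_0=1/10$.

**Assumption 4.1.1.** There are $n$ i.i.d. units with $Y_j\in[0,1]$, observed in one of two ways.

- We see $(X,Y_0,\ldots,Y_J)$. In this case set $\kappa=1$.
- We see $(X,D,Y_D)$. The treatment $D$ is independent of the potential outcomes given $X$, with known propensities $p_j(X)\ge\kappa>0$.

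A law $P$ of $(X,Y_0,\ldots,Y_J)$ is *correctly specified* if some $\phi^*\in\Pi$ satisfies $g_{\phi^*(X)}(X)=\max_jg_j(X)$ almost surely. Let $\Delta(x)$ be the difference between the largest and second largest of $g_0(x),\ldots,g_J(x)$. The model $\mathcal P$ satisfies one of the next two assumptions.

**Assumption 4.1.2** (No margin). $\mathcal P$ contains every correctly specified law with $P_X=\mu$, and every $P\in\mathcal P$ has $P_X\le\bar f\mu$. In this case we set $\omega\equiv1$.

**Assumption 4.1.2′** (Margin). Let $\omega:(0,\infty)\to[0,1]$ be nondecreasing with $\omega(h_0)=1$. The model $\mathcal P$ consists of all correctly specified laws with

$$
P_X\le\bar f\mu,\qquad P\{\Delta(X)<t\}\le\omega(t)\quad\text{for all }t>0.
$$

There is a set $\mathcal X_0$ with $\bar f\mu(\mathcal X_0)\ge1$ on which all rules in $\Pi$ agree.

Assumption 4.1.2 covers a known covariate distribution, with or without correct specification. Since $\Pi$ is arbitrary, it may encode budget constraints.

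In Assumption 4.1.2′, the choice $\omega(t)=\min\{1,(10t)^\alpha\}$ is the usual margin assumption with exponent $\alpha$. The choice $\omega(t)=1(t>h)$, with $h<h_0$, is a hard margin. The set $\mathcal X_0$ consists of cases whose treatment is not in question. It can be a single added covariate value.

Define

$$
\mathrm{Est}_n=\inf_T\sup_{P\in\mathcal P}\mathbb E_P|T-\gamma|,\qquad
\mathrm{Reg}_n=\inf_{\hat\phi}\sup_{P\in\mathcal P}\mathbb E_P\left[\gamma-W(\hat\phi)\right],
$$

where $\hat\phi$ takes values in $\Pi$. For a measure $\nu$, put $d_\nu(\phi,\psi)=\nu\{\phi\ne\psi\}$. Let $N(\delta,\nu)$ be the supremum of the sizes of subsets of $\Pi$ whose pairwise $d_\nu$ distances are at least $\delta$.

**Definition 4.1.1** (Packing rate). A triple $(\nu,h,\delta)$ is *feasible at $n$* if $0<h\le h_0$, $\delta>0$, and

$$
\nu\le\mu,\qquad\nu(\mathcal X)\le\omega(h),\qquad\log N(\delta,\nu)\ge nh^2\delta.
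$$

Let $\rho_n$ be the supremum of $h\delta$ over feasible triples, with $\sup\emptyset=0$. Put $\rho_n^+=\rho_n+n^{-1/2}$.

Here $\nu$ is a subpopulation in which treatment effects have size $h$. Confusing two rules at distance $\delta$ costs $h\delta$ in welfare. The sample carries information of order $nh^2\delta$ about which of them is better.

### 4.2 The equivalence theorem

Write $\Lambda_n=\exp\left(2\sqrt{\log n\,\log\log n}\right)$, so that $\Lambda_n=n^{o(1)}$.

**Theorem 4.2.1.** *Let Assumption 4.1.1 and either Assumption 4.1.2 or 4.1.2′ hold. There are constants $c,C>0$, depending only on $\kappa$ and $\bar f$, such that for all $n\ge4$:*

1. *$c\Lambda_n^{-1}(\mathrm{Reg}_n+n^{-1/2})\le\mathrm{Est}_n\le\mathrm{Reg}_{\lfloor n/2\rfloor}+Cn^{-1/2}$.*
2. *Both $\mathrm{Est}_n$ and $\mathrm{Reg}_n+n^{-1/2}$ lie between $c\Lambda_n^{-1}\rho_n^+$ and $C(\log n)^3\rho_n^+$.*
3. *If an estimator satisfies $\sup_{P\in\mathcal P}P(|T-\gamma|>\epsilon)\le1/4$, then $\epsilon\ge c\Lambda_n^{-1}(\mathrm{Reg}_n+n^{-1/2})$.*

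The theorem follows from three propositions, each stated under its assumptions. The first applies Section 3 to one packing. Call $(\nu,h)$ *usable* if $0<h\le h_0$ and

- under Assumption 4.1.2, $\nu=\mu$;
- under Assumption 4.1.2′, $\nu\le\mu$, $\nu(\mathcal X_0)=0$ and $\nu(\mathcal X)\le\omega(h)$.

**Proposition 4.2.2.** *Let $(\nu,h)$ be usable. Let $S\subset\Pi$ be finite, with $|S|\ge16$ and all pairwise $d_\nu$ distances in $[\delta,4\delta]$. If $R\ge2$ is an integer with*

$$
4608\,R\,nh^2\delta\le(\log|S|)^{1-1/R}, \tag{5}
$$

*then every estimator, possibly randomized and using all potential outcomes, satisfies*

$$
\sup_{P\in\mathcal P}\left(\mathbb E_P(T-\gamma)^2\right)^{1/2}\ge\frac{h\delta}{12\,(12R)^R}.
$$

A larger $R$ weakens condition (5) but shrinks the separation. Balancing the two effects gives the next result.

**Proposition 4.2.3.** *Let $n\ge4$. If an estimator, possibly randomized and using all potential outcomes, satisfies $\sup_{P\in\mathcal P}P(|T-\gamma|>\epsilon)\le1/4$, then*

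$$
\epsilon\ge c\,(\log n)^3\Lambda_n^{-1}\rho_n^+
$$

*for an absolute constant $c>0$.*

**Proposition 4.2.4.** *For $n\ge2$, empirical welfare maximization over a suitable finite subset of $\Pi$ has expected regret at most $C(\log n)^3\rho_n^+$, uniformly over $\mathcal P$.*

**Remark 4.2.1.** Proposition 4.2.3 allows the statistician to see all potential outcomes. It therefore also applies to adaptively assigned treatments and to unknown propensities. Each family of laws in its proof has a single covariate distribution, so unlabeled covariate data do not help. Outside $\mathcal X_0$, the regression functions in the proof are weighted votes of $O(\sqrt{\log n})$ rules from $\Pi$.

## 5 Implications

### 5.1 Root-$n$ inference

In this subsection and the next, $\kappa$ and $\bar f$ are fixed. The class and the model may depend on $n$, unless stated otherwise.

**Corollary 5.1.1.** *Under the conditions of Theorem 4.2.1:*

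1. *Every interval that covers $\gamma$ with probability at least $7/8$ for all $P\in\mathcal P$ has worst case expected length at least $c\Lambda_n^{-1}(\mathrm{Reg}_n+n^{-1/2})$.*
2. *If some estimator satisfies $\sqrt n(T-\gamma)=O_P(1)$ uniformly over $\mathcal P$, then $\mathrm{Reg}_n\le n^{-1/2+o(1)}$. Conversely, such an estimator exists if $\mathrm{Reg}_{\lfloor n/2\rfloor}=O(n^{-1/2})$.*

Feng, Hong and Nekipelov (2024, section 5) pass from fast regret to root-$n$ inference. In the present models this implication can be reversed, up to the factor $\Lambda_n$.

### 5.2 Explicit rates

Write $H(\delta)=\log N(\delta,\mu)$.

**Corollary 5.2.1.** *Let $\Pi$ and $\mu$ be fixed, with $H(\delta)=\delta^{-\zeta+o(1)}$ as $\delta\downarrow0$ for some $\zeta\ge0$. Then, for every $\omega$,*

$$
\mathrm{Est}_n=n^{-\min\{1/2,\;1/(1+\zeta)\}+o(1)}.
$$

Thus no margin assumption rescues root-$n$ inference when $\zeta>1$. For Lebesgue measure on $[0,1]^d$ with $d\ge2$, the classical entropy exponents (Dudley, 2014, chapter 8) give the following rates.

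| Treated region | $\zeta$ | Exponent of $\mathrm{Est}_n$ |
|---|---|---|
| Below a $\beta$-Hölder graph | $(d-1)/\beta$ | $\min\{1/2,\ \beta/(\beta+d-1)\}$ |
| Convex | $(d-1)/2$ | $\min\{1/2,\ 2/(d+1)\}$ |
| Monotone | $d-1$ | $1/d$ |

The margin does matter for classes of growing dimension.

**Corollary 5.2.2.** *Fix $A$, $\delta_0>0$ and $\alpha\ge0$. Let $1\le v\le n$, and suppose that $H(\delta_0)\ge v/A$ and $H(\delta)\le Av\log(2/\delta)$ for $\delta\le1$. If $\omega(t)=\min\{1,(10t)^\alpha\}$, then*

$$
\mathrm{Est}_n=n^{o(1)}\left[n^{-1/2}+(v/n)^{(1+\alpha)/(2+\alpha)}\right].
$$

*The exponent $1/2$ is attained if and only if $v\le n^{\alpha/(2+2\alpha)+o(1)}$.*

An example is the class of linear rules $1(u^Tx>0)$ in $\mathbb R^v$. Take $\mu$ to be standard normal under Assumption 4.1.2. Under Assumption 4.1.2′, take an equal mixture of the standard normal and an atom at zero, with $\bar f=2$. For $\alpha=1$ the critical dimension is $n^{1/4}$.

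### 5.3 Classification and the ROC curve

**Corollary 5.3.1.** *Let $J=1$ with full observability. Theorem 4.2.1 remains true when $\mathcal P$ is restricted to laws with $Y_1=1-Y_0=Y\in\{0,1\}$.*

Here $1-\gamma$ is the smallest misclassification probability in $\Pi$. So, for every class and every feature distribution, estimating this probability from labeled samples has the same rate exponent as the excess risk of learning plus $n^{-1/2}$.

**Remark 5.3.1.** Let $\beta(u)$ be the optimal ROC curve and $p=\mathbb EY$, with $\beta\equiv1$ if $p\in\{0,1\}$. Under correct specification,

$$
\gamma=\sup_{0\le u\le1}\{p\,\beta(u)+(1-p)(1-u)\}.
$$

Substituting the sample mean $\hat p$ and any estimator $\hat\beta$ gives an error of at most $\|\hat\beta-\beta\|_\infty+|\hat p-p|$. In a correctly specified model, the minimax sup-norm risk for the optimal ROC curve is therefore at least $\mathrm{Est}_n-n^{-1/2}$.

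## 6 Conclusion

When a model restricts the allocation rule, the optimal value cannot be estimated at a better polynomial rate than the rule can be learned. The common rate is determined by packing numbers, and sample splitting attains it up to a subpolynomial factor.

The result has three limits. First, we do not know whether $\Lambda_n$ can be replaced by a power of $\log n$. Second, under a margin assumption we let the covariate density vary below a fixed bound, so the case of a single fixed density remains open. Third, the theorem does not cover models that restrict the regression functions themselves. The linear Gaussian example shows that the equivalence can fail there. Theorem 3.2.2 does not involve the value functional, and it may be useful in such models as well.

## A Appendix

### A.1 Proofs of section 3

**Proof of Lemma 3.1.1.**

**step 1** For a probability $w$ on $S$, let $\theta\sim w$ and $U=\theta+\sigma\xi$, where $\xi$ is an independent standard normal vector in $\mathbb V$. Let $w$ maximize the continuous function

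$$
\Phi(w)=\mathrm{Ent}(w)-2I(\theta;U)
$$

over the simplex, where $I$ is mutual information.

For any prior and any fixed $\theta^\circ\in S$, the mutual information is at most the mean Kullback–Leibler divergence of $N(\theta,\sigma^2\mathrm{Id})$ from $N(\theta^\circ,\sigma^2\mathrm{Id})$. Hence $0\le I\le b^2/(2\sigma^2)$. Comparison with the uniform prior gives

$$
\mathrm{Ent}(w)\ge\Phi(w)\ge\log|S|-b^2/\sigma^2.
$$

**step 2** Let $f$ be a function on the support of $w$ with $\mathbb Ef(\theta)=0$. For small $t$ of either sign, $w_t=(1+tf)w$ is a probability. Passing from $w$ to $w_t$ multiplies the density of $U$ by $1+t\tilde f$, where $\tilde f=\mathbb E[f(\theta)\mid U]$ is bounded and has mean zero.

The second derivative of $\mathrm{Ent}(w_t)$ at zero is $-\mathbb Ef^2$. That of the differential entropy of $U$ is $-\mathbb E\tilde f^2$, and this entropy differs from $I(\theta;U)$ by a constant. Since $t=0$ maximizes $\Phi(w_t)$,

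$$
\mathbb E\tilde f^2\le\tfrac12\,\mathbb Ef^2.
$$

**step 3** Let $u$ be a polynomial with $\mathbb Eu(U)=0$, and take $f(\theta)=\mathbb E[u(U)\mid\theta]$. By step 2,

$$
\mathbb Ef^2=\mathbb E[\tilde f\,u(U)]\le\left(\tfrac12\mathbb Ef^2\right)^{1/2}\left(\mathbb Eu(U)^2\right)^{1/2}.
$$

Thus $2\mathbb Ef^2\le\mathbb Eu(U)^2=\mathbb Ef^2+\mathbb E\,\mathrm{Var}(u(U)\mid\theta)$. For every polynomial $u$ we conclude that

$$
\mathrm{Var}\left(\mathbb E[u(U)\mid\theta]\right)\le\mathbb E\,\mathrm{Var}(u(U)\mid\theta). \tag{A.1}
$$

Gaussian smoothing changes a polynomial only in terms of lower degree, so it is a bijection on polynomials. Given $G$, choose $u$ with $\mathbb Eu(x+\sigma\xi)=G(x)$ for all $x$. Parseval's identity for the Hermite expansion gives

$$
\mathrm{Var}\,u(x+\sigma\xi)=\sum_{r\ge1}\frac{\sigma^{2r}}{r!}\left\|\mathbb E\nabla^ru(x+\sigma\xi)\right\|^2=\sum_{r\ge1}\frac{\sigma^{2r}}{r!}\|\nabla^rG(x)\|^2.
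$$

Substituting in (A.1) proves (3). ∎

**Proof of Lemma 3.1.2.**

**step 1** Consider the linear map that sends a polynomial map $P$ of degree at most $R-1$ to $(\mathbb E_w\nabla^rP)_{r<R}$. It is injective, because the top derivative of a nonzero polynomial is a nonzero constant. By counting dimensions, it maps onto the space of tuples of tensors that are symmetric in their differentiation indices.

So there is a unique such $P_G$ with $\mathbb E_w\nabla^rP_G=\mathbb E_w\nabla^rG$ for all $r<R$, and it depends linearly on these tensors. Define the $\chi_r$ by

$$
\mathbb E_w\langle\theta,P_G(\theta)\rangle=\sum_{r<R}\chi_r(\mathbb E_w\nabla^rG).
$$

**step 2** Put $\tilde G=G-P_G$, $\eta=\sigma^2M$ and $u_r=\sigma^{2r}\mathbb E_w\|\nabla^r\tilde G\|^2$. For $s\ge R$ we have $\nabla^s\tilde G=\nabla^sG$, so $u_s\le K(s+1)!\,\eta^s$.

For $r<R$, every entry of $\nabla^r\tilde G$ has mean zero. Applying (3) to each entry and summing gives

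$$
u_r\le\sum_{s>r}\frac{u_s}{(s-r)!}\le\sum_{s=r+1}^{R-1}u_s+\bar u,
$$

where

$$
\bar u=K\sum_{s\ge R}\frac{(s+1)!\,\eta^s}{(s-R)!}=\frac{K(R+1)!\,\eta^R}{(1-\eta)^{R+2}}.
$$

Downward induction gives $u_r\le2^{R-1-r}\bar u$. Since $\eta\le1/2$ and $(R+1)!\le2R^R$, we obtain $u_0\le4K(4R\eta)^R$.

Finally, $\mathbb E_w\tilde G=0$ implies

$$
|\mathbb E_w\langle\theta,\tilde G\rangle|=|\mathbb E_w\langle\theta-\mathbb E_w\theta,\tilde G\rangle|\le b\sqrt{u_0}.\qquad∎
$$

**Proof of Lemma 3.2.1.** The derivative vanishes for $r>n$, so let $r\le n$. Regard a symmetric tensor $A\in\mathbb V^{\otimes r}$ as a function of $r$ observations, and put

$$
k_A(z_1,\ldots,z_r)=\frac{A(z_1,\ldots,z_r)}{q(z_1)\cdots q(z_r)}.
$$

Differentiating the product in $F$ gives

$$
\langle\nabla^rF(v),A\rangle=\mathbb E_q[T\,U_A],\qquad U_A=r!\sum_{i_1<\cdots<i_r}k_A(Z_{i_1},\ldots,Z_{i_r}).
$$

Elements of $\mathbb V$ have $Q$-mean zero, so $k_A$ has $q$-mean zero in each argument. The summands are therefore centered and uncorrelated. Also $\mathbb E_qk_A^2\le2^r\|A\|^2$, because $q\ge1/2$. Hence

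$$
\mathbb E_qU_A^2\le(r!)^2\binom nr2^r\|A\|^2\le r!\,(2n)^r\|A\|^2.
$$

Take $A=\nabla^rF(v)$ and apply the Cauchy–Schwarz inequality. ∎

**Proof of Theorem 3.2.2.**

**step 1** Put $k=\log|S|$ and $\sigma^2=2b^2/k$. Let $w$ be the prior of Lemma 3.1.1, so that $\mathrm{Ent}(w)\ge k/2$. If $w_{\max}$ is its largest atom, then $\mathrm{Ent}(w)\le\log2+(1-w_{\max})k$. Since $k\ge4\log2$,

$$
\mathbb P(\theta_0\ne\theta_1)\ge1-w_{\max}\ge1/4.
$$

**step 2** Fix $t$ and write $a_l=a_l(t)$. Define polynomial maps

$$
G_l(x)=\mathbb E\,\nabla F\Big(a_lx+\sum_{m\ne l}a_m\theta_m\Big).
$$

They satisfy

$$
\frac d{dt}\mathbb EF(\Theta_t)=\sum_l\dot a_l\,\mathbb E_w\langle\theta,G_l(\theta)\rangle,\qquad
\mathbb E_w\nabla^rG_l=a_l^r\,\mathbb E\nabla^{r+1}F(\Theta_t).
$$

By Jensen's inequality, Lemma 3.2.1 and $a_l\le3$,

$$
\mathbb E_w\|\nabla^rG_l\|^2\le9^r(r+1)!\,(2n)^{r+1}V.
$$

We may thus take $K=2nV$ and $M=18n$ in Lemma 3.1.2.

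Put $y=nb^2/k$. Condition (4) says $144Ry\le k^{-1/R}$. In particular $y\le1/288$, so $\sigma^2M=36y\le1/2$. The remainder in Lemma 3.1.2 is at most

$$
2b\sqrt{2nV}\,(144Ry)^{R/2}\le2b\sqrt{2nV/k}=2\sqrt{2yV}\le\sqrt V/6.
$$

**step 3** Let $c_r(t)=\chi_r(\mathbb E\nabla^{r+1}F(\Theta_t))$. This number does not depend on $l$. The main terms of the expansion therefore contribute

$$
\sum_{r=0}^{R-1}c_r(t)\sum_l\dot a_l\,a_l^r=\sum_{r=0}^{R-1}\frac{c_r(t)}{r+1}\,\frac d{dt}\sum_la_l^{r+1}=0.
$$

It follows that $\left|\frac d{dt}\mathbb EF(\Theta_t)\right|\le\frac16\sqrt V\sum_l|\dot a_l|$. Integrating over $t$ completes the proof. ∎

**Proof of Lemma 3.2.3.** Let $C_R$ be the Chebyshev polynomial of the first kind of degree $R$, and put

$$
U(x)=(x-2)\,C_R(2Rx-1).
$$

There are $R+1$ points in $[0,1/R]$ at which $U$ alternates in sign with $|U|\ge3/2$. Also $U(2)=0$ and $U(3)>1$. So for $t\in[0,1]$, the polynomial $U-t$ has one root $a_l(t)$ in each of the $R$ intervals between these points, and one root $a_0(t)\in[2,3)$.

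These are all its $R+1$ roots, and they are simple. Each is therefore $C^1$ in $t$, with $\dot a_l=1/U'(a_l)\ne0$, and hence monotone. The total length of the path is at most $1+1/R$.

Only the constant coefficient of $U-t$ varies with $t$. By Newton's identities, the first $R$ power sums of the roots are constant. At $t=0$ we have $a_0=2$, and the other roots are symmetric about $1/(2R)$, so the sum of the roots is $5/2$.

Finally, $C_R(x)\le(2x)^R$ for $x\ge1$. Hence

$$
a_0(1)-2=\frac1{C_R(2Ra_0(1)-1)}\ge(12R)^{-R}.\qquad∎
$$

### A.2 Proofs of section 4

**Proof of Proposition 4.2.2.** Truncating $T$ to $[0,1]$ and averaging over its randomization cannot increase its mean squared error. We may therefore assume that it is a bounded statistic of the fully observed sample. Let $\epsilon$ be its worst case root mean squared error.

**step 1** We first construct the laws. Under Assumption 4.1.2, put $B=\mathcal X$ and $P_X=\mu$. Under Assumption 4.1.2′, put

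$$
B=\mathcal X\setminus\mathcal X_0,\qquad P_X=\nu+(1-\nu(\mathcal X))\,\mu(\cdot\mid\mathcal X_0).
$$

In both cases $P_X\le\bar f\mu$, the restriction of $P_X$ to $B$ is $\nu$, and all rules agree outside $B$. Let $Q$ be the product of $P_X$ and the uniform law on $\{0,1\}^{J+1}$. Fix $\phi^\circ\in S$, and define

$$
q_0(x,y)=1+2h_0(2y_{\phi^\circ(x)}-1)1_{B^c}(x),\qquad
\theta_\phi(x,y)=2h(2y_{\phi(x)}-1)1_B(x).
$$

Let $a$ be the path of Lemma 3.2.3. For $\phi_0,\ldots,\phi_R\in S$, consider

$$
q=q_0+\sum_la_l(t)\,\theta_{\phi_l}.
$$

Since $\sum_la_l=5/2$ and $h\le1/10$, we have $q\ge1/2$. It is a density with covariate distribution $P_X$. Its regression functions are

$$
g_j(x)=\begin{cases}\frac12+h\sum_la_l(t)\,1(\phi_l(x)=j),&x\in B,\\[2pt] \frac12+h_0\,1(\phi^\circ(x)=j),&x\notin B.\end{cases} \tag{A.2}
$$

We have $a_0\ge2$ and $\sum_{l\ge1}a_l\le1/2$. So $\phi_0$ is the first-best rule, with $\Delta\ge h$ on $B$ and $\Delta=h_0$ elsewhere.

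Under Assumption 4.1.2′, the probability $P(\Delta<u)$ is zero for $u\le h$. It is at most $\nu(\mathcal X)\le\omega(u)$ for $h<u\le h_0$, and $\omega(u)=1$ for larger $u$. All these laws therefore belong to $\mathcal P$.

**step 2** The functions $\theta_\phi$ are bounded and have $Q$-mean zero. They satisfy

$$
\|\theta_\phi-\theta_\psi\|^2_{L^2(Q)}=8h^2d_\nu(\phi,\psi)\le32h^2\delta,
$$

and distinct rules in $S$ give distinct functions. Thus (5) implies (4) with $b^2=32h^2\delta$.

Draw $\phi_0,\ldots,\phi_R$ independently from the prior of Theorem 3.2.2. Write $\mathbb E_t$ for expectation over both the draws and the data when the weights are $a(t)$. The variance of $T$ is at most $\epsilon^2$ under every law in step 1, so

$$
|\mathbb E_1T-\mathbb E_0T|\le\epsilon. \tag{A.3}
$$

Moreover, $\bar d:=\mathbb E\,d_\nu(\phi_0,\phi_1)\ge\delta/4$.

**step 3** By (A.2),

$$
\gamma=W(\phi_0)=\frac12+h_0P_X(B^c)+\frac52h\,\nu(\mathcal X)-h\sum_{l\ge1}a_l(t)\,d_\nu(\phi_0,\phi_l).
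$$

Since $\sum_{l\ge1}a_l=5/2-a_0$,

$$
\mathbb E_1\gamma-\mathbb E_0\gamma=h\bar d\,(a_0(1)-a_0(0))\ge\frac{h\delta}{4(12R)^R}.
$$

The bias of $T$ is at most $\epsilon$ under each law. Together with (A.3), this bounds the left side by $3\epsilon$. ∎

**Proof of Proposition 4.2.3.** Put $L=\log n$.

**step 1** We show that $\epsilon\ge1/(20\sqrt n)$. Fix $\phi\in\Pi$. Take $X\sim\mu$, and let the outcomes have conditional density $1+2s(2y_{\phi(x)}-1)$ relative to the uniform law on $\{0,1\}^{J+1}$. For $s=h_0$ and $s=h_0+1/(10\sqrt n)$, these laws are in $\mathcal P$ and have $\gamma=1/2+s$.

The $\chi^2$ divergence of the second law from the first is at most $1/(20n)$. By Pinsker's inequality, the two sample distributions are at total variation distance less than $1/2$. If $2\epsilon<1/(10\sqrt n)$, the two events on which $T$ is accurate would be disjoint, and each would have probability at least $3/4$ under its own law. This is a contradiction.

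It remains to prove $\epsilon\ge cL^3\Lambda_n^{-1}h\delta$ for every feasible $(\nu,h,\delta)$. Feasibility forces $\delta\le1$. Since $L^4/\Lambda_n$ is bounded, the bound just proved handles the case $h\delta\le L/\sqrt n$. It also handles all $n$ below any absolute constant. Assume from now on that $n$ is large and $h\delta>L/\sqrt n$. Then $k_0=nh^2\delta$ satisfies $L^2\le k_0\le n$.

**step 2** We extract a packing with comparable distances. Under Assumption 4.1.2, replace $\nu$ by $\mu$, which only increases distances. Under Assumption 4.1.2′, restrict $\nu$ to the complement of $\mathcal X_0$, which leaves them unchanged.

Let $S_0\subset\Pi$ be a finite $\delta$-separated set with $\log|S_0|\ge k_0$. Recursively, let $S_{i+1}$ be a maximal $2^{i+1}\delta$-separated subset of $S_i$. For $m=\lfloor\log_2(1/\delta)\rfloor+1$, the set $S_m$ is a single point. Since $\delta\ge n^{-1/2}$, we have $m\le L$. Hence $|S_i|/|S_{i+1}|\ge e^{k_0/L}$ for some $i<m$.

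Every point of $S_i$ is within $2^{i+1}\delta$ of a point of $S_{i+1}$. One of these balls therefore contains a set $S\subset S_i$ with

$$
\log|S|\ge k_0/L\ge\log16.
$$

Its pairwise distances lie in $[\delta',4\delta']$, where $\delta'=2^i\delta\ge\delta$.

**step 3** We pass to mean squared error. Apply $T$, truncated to $[0,1]$, to $\lceil16L\rceil$ independent samples and take a median. This estimator uses $n'\le17Ln$ observations. By Hoeffding's inequality, its error exceeds $\epsilon$ with probability at most $e^{-2L}=n^{-2}$. Its root mean squared error is thus at most $\epsilon+1/n\le21\epsilon$, by step 1.

**step 4** We rescale the packing. For an integer $R\ge2$, put

$$
s=\left(4608\cdot17\,RL^2n^{1/R}\right)^{-1},
$$

and define

$$
(\nu_*,h_*,\delta_*)=\begin{cases}(\mu,\ sh\delta/\delta',\ \delta')&\text{under Assumption 4.1.2},\\ ((s\delta/\delta')\nu,\ h,\ s\delta)&\text{under Assumption 4.1.2}'.\end{cases}
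$$

In both cases $(\nu_*,h_*)$ is usable, and the $d_{\nu_*}$ distances in $S$ lie in $[\delta_*,4\delta_*]$. Also $h_*\delta_*=sh\delta$ and $h_*^2\delta_*\le sh^2\delta$. Because $k_0/L\le n$,

$$
4608\,R\,n'h_*^2\delta_*\le\frac{k_0}{L\,n^{1/R}}\le(k_0/L)^{1-1/R}\le(\log|S|)^{1-1/R}.
$$

Proposition 4.2.2, applied with sample size $n'$, now gives

$$
21\epsilon\ge\frac{s\,h\delta}{12(12R)^R}.
$$

Choose $R=\lceil\sqrt{2L/\log L}\,\rceil$. Then

$$
\log\frac{(12R)^R}{s}=R\log(12R)+\frac LR+O(\log L)=(\sqrt2+o(1))\sqrt{L\log L}.
$$

Since $\sqrt2<2$, we obtain $\epsilon\ge cL^3\Lambda_n^{-1}h\delta$. ∎

For the upper bounds, put $\Gamma(\phi)=Y_{\phi(X)}$ under full observability, and $\Gamma(\phi)=Y_D1(D=\phi(X))/p_D(X)$ otherwise. In both cases $0\le\Gamma(\phi)\le1/\kappa$ and $\mathbb E\Gamma(\phi)=W(\phi)$. Also $\Gamma(\phi)=\Gamma(\psi)$ whenever $\phi(X)=\psi(X)$.

**Proof of Proposition 4.2.4.** Put $\epsilon=2\rho_n+\sqrt{\log n/n}$. If $\epsilon\ge h_0$ the claim is trivial, so assume $\epsilon<h_0$. Let $h_i=2^{-i}h_0$, and let $m$ be the largest index with $h_m\ge\epsilon$. Then $h_m<2\epsilon$ and $m+1\le C\log n$. Write $r(\phi)=\gamma-W(\phi)$.

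**step 1** Fix $P\in\mathcal P$, and put $B_0=\mathcal X$.

- Under Assumption 4.1.2′, let $\phi^*$ be the first-best rule, and put $B_i=\{\Delta<h_i\}$ for $i\ge1$.
- Under Assumption 4.1.2, choose $\phi^*\in\Pi$ with $r(\phi^*)\le\epsilon$, and put $B_i=\mathcal X$ for all $i$.

In both cases, for all $\phi\in\Pi$ and $i<m$,

$$
P_X\left(\{\phi\ne\phi^*\}\cap(B_i\setminus B_{i+1})\right)\le2r(\phi)/h_i. \tag{A.4}
$$

In the first case this holds because $\Delta\ge h_i/2$ outside $B_{i+1}$. In the second the set is empty.

Let $\nu_0=\mu$, and for $i\ge1$ let $\nu_i$ be the restriction of $P_X/\bar f$ to $B_i$. Then $\nu_i\le\mu$ and $\nu_i(\mathcal X)\le\omega(h_i)$. Let $\mathcal N_i$ be a maximal $(\epsilon/h_i)$-separated subset of $\Pi$ for $d_{\nu_i}$. Since $\epsilon>\rho_n$, the triple $(\nu_i,h_i,\epsilon/h_i)$ is not feasible. Therefore

$$
\log|\mathcal N_i|<nh_i\epsilon.
$$

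The set $\mathcal N_0$ can be chosen without knowing $P$. Let $\hat\phi$ maximize the sample mean $\mathbb P_n\Gamma(\phi)$ over $\mathcal N_0$.

**step 2** For $i<m$ and $\psi\in\mathcal N_i$, choose $\psi^+\in\mathcal N_{i+1}$ with $d_{\nu_{i+1}}(\psi,\psi^+)<\epsilon/h_{i+1}$, and put

$$
f_{i,\psi}=(\Gamma(\psi)-\Gamma(\phi^*))1_{B_i\setminus B_{i+1}}+(\Gamma(\psi)-\Gamma(\psi^+))1_{B_{i+1}}.
$$

For $\psi\in\mathcal N_m$, put $f_{m,\psi}=(\Gamma(\psi)-\Gamma(\phi^*))1_{B_m}$. All these functions are bounded by $1/\kappa$ in absolute value.

Given $\phi\in\mathcal N_0$, define $\phi^{(0)}=\phi$ and $\phi^{(i+1)}=(\phi^{(i)})^+$. The sum telescopes:

$$
\Gamma(\phi)-\Gamma(\phi^*)=\sum_{i=0}^mf_{i,\phi^{(i)}}.
$$

The sets $B_i$ are nested, so

$$
P_X\left(\{\phi^{(i)}\ne\phi\}\cap B_i\right)\le\sum_{l=1}^i\bar f\epsilon/h_l\le2\bar f\epsilon/h_i.
$$

Combining this with (A.4) and the choice of $\psi^+$ gives

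$$
Pf_{i,\phi^{(i)}}^2\le\frac{2r(\phi)+4\bar f\epsilon}{\kappa^2h_i}. \tag{A.5}
$$

For $i=m$, the same bound holds because $h_m<2\epsilon$.

**step 3** Put $u_i=nh_i\epsilon+\log n$. Since $h_i\ge\epsilon$ and $n\epsilon^2\ge\log n$, we have $u_i\le2nh_i\epsilon$. By Bernstein's inequality and a union bound, with probability at least $1-2(m+1)/n$,

$$
|(\mathbb P_n-P)f_{i,\psi}|\le\sqrt{\frac{2u_i\,Pf_{i,\psi}^2}{n}}+\frac{2u_i}{\kappa n}\quad\text{for all }i\le m,\ \psi\in\mathcal N_i.
$$

On this event, (A.5) shows that every $\phi\in\mathcal N_0$ satisfies

$$
|(\mathbb P_n-P)(\Gamma(\phi)-\Gamma(\phi^*))|\le C(m+1)\sqrt{(r(\phi)+\epsilon)\epsilon}.
$$

Some $\bar\phi\in\mathcal N_0$ has $d_\mu(\bar\phi,\phi^*)<10\epsilon$, and hence $r(\bar\phi)\le(1+10\bar f)\epsilon$. Using $\mathbb P_n\Gamma(\hat\phi)\ge\mathbb P_n\Gamma(\bar\phi)$, we obtain

$$
r(\hat\phi)\le C\epsilon+C(m+1)\sqrt{(r(\hat\phi)+\epsilon)\epsilon}.
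$$

Solving gives $r(\hat\phi)\le C(m+1)^2\epsilon$. The complement of the event adds at most $2(m+1)/n\le C\epsilon$ to the expected regret. ∎

**Proof of Theorem 4.2.1.** Propositions 4.2.3 and 4.2.4 together give part 3. By Markov's inequality, Proposition 4.2.3 also gives

$$
\mathrm{Est}_n\ge c(\log n)^3\Lambda_n^{-1}\rho_n^+. \tag{A.6}
$$

With Proposition 4.2.4, this proves the left inequality of part 1.

For the right inequality, learn $\hat\phi$ on $\lfloor n/2\rfloor$ observations and average $\Gamma(\hat\phi)$ over the others. Given $\hat\phi$, this average has mean $W(\hat\phi)$ and variance at most $2/(\kappa^2n)$.

For part 2, let $n'\ge n$. If $(\nu,h,\delta)$ is feasible at $n$, then $((n/n')\nu,\,h,\,(n/n')\delta)$ is feasible at $n'$. Hence $\rho_{n'}\ge(n/n')\rho_n$.

The upper bounds in part 2 now follow from Proposition 4.2.4, part 1 and $\rho_{\lfloor n/2\rfloor}\le3\rho_n$. The lower bound for $\mathrm{Est}_n$ is (A.6). The lower bound for $\mathrm{Reg}_n+n^{-1/2}$ follows from (A.6) at $2n$, using

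$$
\mathrm{Est}_{2n}\le\mathrm{Reg}_n+Cn^{-1/2},\qquad\rho_{2n}\ge\rho_n/2,\qquad\Lambda_{2n}\le C\Lambda_n.\qquad∎
$$

### A.3 Proofs of section 5

**Proof of Corollary 5.1.1.** Let $\ell$ be the worst case expected length of the interval. Its midpoint errs by more than $4\ell$ only if the interval misses $\gamma$ or is longer than $8\ell$. This has probability at most $1/4$, so part 3 of Theorem 4.2.1 proves the first claim. The second claim follows from parts 3 and 1. ∎

**Proof of Corollary 5.2.1.** By part 2 of Theorem 4.2.1, it suffices to evaluate $\rho_n^+$. Fix $\zeta'>\zeta$. For a feasible triple, put $r=h\delta$. Then $r\le\delta\le1$ and

$$
nr^2\le\delta H(\delta)\le C\delta^{1-\zeta'}.
$$

If $\zeta'\le1$, this gives $r\le Cn^{-1/2}$. Otherwise $nr^2\le Cr^{1-\zeta'}$, so $r\le Cn^{-1/(1+\zeta')}$.

Conversely, let $0<\zeta''<\zeta$. For large $n$, the triple $(\mu,h_0,n^{-1/(1+\zeta'')})$ is feasible. Now let $\zeta'$ and $\zeta''$ tend to $\zeta$. ∎

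**Proof of Corollary 5.2.2.** Consider a feasible triple with $r=h\delta\ge1/n$. Then $nhr\le H(\delta)\le Av\log(2n)$. Also $\delta\le\omega(h)=(10h)^\alpha$, so $h\ge c\,r^{1/(1+\alpha)}$. These two facts give

$$
r\le C\left(v\log(2n)/n\right)^{(1+\alpha)/(2+\alpha)}.
$$

Conversely, take $h=c_0(v/n)^{1/(2+\alpha)}$, $\nu=\omega(h)\mu$ and $\delta=\delta_0\omega(h)$. For a small constant $c_0$,

$$
nh^2\delta=10^\alpha\delta_0c_0^{2+\alpha}v\le v/A\le H(\delta_0)=\log N(\delta,\nu).
$$

This triple is feasible, and $h\delta\ge c(v/n)^{(1+\alpha)/(2+\alpha)}$. Apply part 2 of Theorem 4.2.1. ∎

**Proof of Corollary 5.3.1.** Proposition 4.2.4 and the sample splitting bound hold on any submodel. It remains to transfer the lower bounds.

Given an observation from one of the laws used in Propositions 4.2.2 and 4.2.3, toss a fair coin and set $Y$ equal to $Y_1$ or $1-Y_0$ accordingly. Then $\mathbb E(Y\mid X)=(1+g_1-g_0)/2$. The resulting classification law has the same covariate distribution, first-best rule and gap $\Delta$, so it lies in the restricted model. Its optimal value is

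$$
\gamma'=\gamma+\tfrac12-\tfrac12\,\mathbb E(g_0+g_1).
$$

By (A.2), $\mathbb E(g_0+g_1)$ is the same for all laws in the proof of Proposition 4.2.2. An estimator of $\gamma'$ thus yields an estimator of $\gamma$ with the same error on those laws, and that proposition holds in the restricted model.

For the two laws in step 1 of Proposition 4.2.3, $\gamma'=(1+s)/2$, which only halves the separation. The rest of the proof is unchanged. ∎
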